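\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\on}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\dom}{dom}

\title[Unbounded reals and Cohen reals]{Consistently, every ccc forcing that adds an unbounded real adds a Cohen real}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is consistent, relative to ZFC, that every ccc forcing which adds an unbounded real adds a Cohen real. This answers a question of Shelah. The continuum can be arbitrarily large. Relative to a supercompact cardinal we also prove the consistency of the modified Prikry conjecture: every ccc complete Boolean algebra either is a Maharam algebra or adds a Cohen real below some condition.
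\end{abstract}

\maketitle

\section{Introduction}

Prikry asked whether it is consistent that every nontrivial ccc forcing adds a Cohen real or a random real (see \cite{Ve}). The question splits into two parts, according to whether the forcing adds an \emph{unbounded real}, that is, a member of $\omega^\omega$ not dominated by any ground model function. Shelah posed the unbounded part in \cite[\S13]{Sh630}:
\begin{quote}
Is it consistent that every c.c.c.\ forcing notion adding an unbounded real adds a Cohen real?
\end{quote}

\subsection*{Previous results}
Positive answers were known for the following restricted classes of forcings.
\begin{itemize}
\item \emph{Definable forcings.} Shelah \cite{Sh480} proved in ZFC that every Souslin ccc forcing adding an unbounded real adds a Cohen real.
\item \emph{Small forcings.} Ros{\l}anowski and Shelah \cite{RoSh} showed that, consistently, $\mathfrak c>\aleph_1$ and every atomless ccc forcing of size less than $\mathfrak c$ adds a Cohen real.
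\item \emph{$\sigma$-centered forcings.} B{\l}aszczyk and Shelah \cite{BlSh} proved that there is an atomless $\sigma$-centered forcing adding no Cohen real if and only if there is a nowhere dense ultrafilter. Shelah \cite{Sh594} showed that consistently there are no such ultrafilters. See also Raghavan and Stepr\=ans \cite{RaSt} and, for $\mathfrak c>\aleph_2$, Cancino-Manr\'iquez and Zapletal \cite{CaZa}.
\end{itemize}
Since P-points are nowhere dense, the statement in Shelah's question fails under CH and under Martin's Axiom.

For the bounded part, recall that a \emph{Maharam algebra} is a complete Boolean algebra carrying a strictly positive continuous submeasure. By Talagrand \cite{Ta}, it need not be a measure algebra. Balcar, Jech and Paz\'ak \cite{BJP} and Veli\v ckovi\'c \cite{Ve} proved that, under the P-ideal dichotomy (PID), every ccc complete Boolean algebra adding no unbounded real is a Maharam algebra. The \emph{modified Prikry conjecture} says that every ccc complete Boolean algebra is a Maharam algebra or adds a Cohen real below some condition. In \cite{Ve} it is obtained for Souslin forcings.

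\subsection*{New results}
We remove all restrictions on the ccc forcing.

\begin{main}\label{A}
Assume CH, and let $\kappa\ge\aleph_2$ satisfy $\kappa^{\aleph_0}=\kappa$. There is a proper, cardinal preserving forcing with the Sacks property which forces $\mathfrak c=\kappa$ and the following statement:
\begin{quote}
For every ccc forcing $\R$, every $\R$-generic extension that contains an unbounded real contains a Cohen real.
\end{quote}
\end{main}

\begin{main}\label{B}
If there is a supercompact cardinal, then the following statements hold in a forcing extension.
\begin{enumerate}
\item Every ccc complete Boolean algebra $B$ has an element $b$ such that $B\on b$ is a Maharam algebra (or $b=0$), and $-b$ forces that there is a Cohen real.
\item Every atomless ccc forcing adds a splitting real.
\item The product of any two atomless ccc forcings adds a Cohen real.
\end{enumerate}
\end{main}

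Statement (1) implies that all weakly distributive ccc complete Boolean algebras are Maharam algebras. So, by Farah and Veli\v ckovi\'c \cite{FV1}, it requires some large cardinal hypothesis.

\subsection*{Method}
The strategy comes from Shelah's proof \cite{Sh723} that consistently no nontrivial ccc forcing has the Laver property. There, a hypothetical ccc forcing assigns a small set to every real, and in particular to each generic real of a long iteration. Every condition of the iterand has extensions that confine this set to essentially disjoint regions. A pressing down argument and a density argument realize these alternatives at different coordinates, and this contradicts the chain condition.

In \cite{Sh723} the small sets are thin trees and the iterand is Mathias forcing. Here we must separate arbitrary nowhere dense sets, which may have measure close to $1$. For this we introduce a forcing built from a group of homeomorphisms that can move every nowhere dense set off itself.

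Three other ideas are borrowed. Building candidates for a Cohen real along an unbounded real, and examining its trees of possible initial segments, goes back to \cite{Sh480,BlSh}. The use of a product of one definable forcing with the Sacks property follows the work of Chodounsk\'y and Guzm\'an \cite{ChGu} on P-points. Our fusion argument is modelled on those for Silver forcing and $E_0$-forcing.

\subsection*{Conventions}
We write $q\le p$ when $q$ is stronger than $p$. Let $C=2^\omega$, and let $[u]=\{z\in C:u\subseteq z\}$ for $u\in2^{<\omega}$. Closed sets are reinterpreted in generic extensions through their trees of initial segments. A real is Cohen over $V$ if it lies in no closed nowhere dense set coded in $V$.

An extension $V\subseteq W$ has the \emph{Sacks property} if for every $f\in\omega^\omega\cap W$ there is a sequence $S\in V$ with $f(n)\in S(n)$ and $|S(n)|\le n+1$ for all $n$.

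\section{A combinatorial principle}

For a sequence $x\in C^\omega$ let
\[
\I_x=\{A\subseteq\omega: x[A]\text{ is nowhere dense in }C\}.
\]
We will prove the consistency of the following principle.
\begin{itemize}
\item[$(\dagger)$] Suppose that a countable family $\A_x\subseteq\I_x$ is given for every $x\in C^\omega$. Then there are $x,y\in C^\omega$ such that $A\cap B$ is finite for all $A\in\A_x$ and $B\in\A_y$.
\end{itemize}

\begin{lem}\label{approach}
Let $x\in C^\omega$, let $A\subseteq\omega$, and let $N\subseteq C$ be closed nowhere dense. Suppose that for each $n$ the set $[x(k)\on n]$ meets $N$ for all but finitely many $k\in A$. Then $A\in\I_x$.
\end{lem}

\begin{proof}
Every point outside $N$ has a neighbourhood that contains $x(k)$ for only finitely many $k\in A$. Hence $N\cup x[A]$ is closed. It is also meager, so it is nowhere dense by the Baire category theorem.
\end{proof}

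\begin{thm}\label{cohen}
Assume $(\dagger)$. Then every ccc generic extension that contains an unbounded real contains a Cohen real.
\end{thm}

\begin{proof}
Suppose that $\R$ is ccc and that $p_0\in\R$ forces that $\dot r\in\omega^\omega$ is unbounded and that there is no Cohen real. For $x\in C^\omega$ define $u_x:\omega^{<\omega}\to2^{<\omega}$ by
\[
u_x(\emptyset)=\emptyset,\qquad u_x(s\cat k)=u_x(s)\cat\bigl(x(k)\on(k+1)\bigr).
\]
Let $\dot c_x$ name $\bigcup_n u_x(\dot r\on n)\in C$. The condition $p_0$ forces that $\dot c_x$ is not Cohen. So there are a maximal antichain $W_x$ below $p_0$ and closed nowhere dense sets $N_{x,p}$, for $p\in W_x$, such that $p\Vdash\dot c_x\in N_{x,p}$. By the ccc, $W_x$ is countable.

For $p\in W_x$ and $s\in\omega^{<\omega}$ put
\[
A_{x,p,s}=\{k:[u_x(s\cat k)]\cap N_{x,p}\ne\emptyset\}.
\]
If $k\in A_{x,p,s}$, then $[x(k)\on(k+1)]$ meets the closed nowhere dense set $\{z:u_x(s)\cat z\in N_{x,p}\}$. So $A_{x,p,s}\in\I_x$ by Lemma~\ref{approach}.

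Apply $(\dagger)$ to the families $\A_x=\{A_{x,p,s}:p\in W_x,\ s\in\omega^{<\omega}\}$ to obtain $x$ and $y$. Choose $p\in W_x$ and $p'\in W_y$ with a common extension $q$, and let
\[
T=\{s\in\omega^{<\omega}:\text{some }q'\le q\text{ forces }s\subseteq\dot r\}.
\]
If $s\cat k\in T$, then $k$ belongs to the finite set $A_{x,p,s}\cap A_{y,p',s}$. Thus $T$ is a finitely branching tree, and all its levels are finite. Since $q$ forces that $\dot r$ is a branch of $T$, it forces that $\dot r$ is bounded by a ground model function. This is a contradiction.
\end{proof}

\section{The forcing}

For each clopen set $U\subseteq C$ other than $\emptyset$ and $C$, choose a homeomorphism of $C$ that interchanges $U$ and $C\setminus U$. Let $\Gamma$ be the countable group generated by these homeomorphisms. Every closed nowhere dense set is contained in such a $U$. Therefore
\begin{equation}\label{move}
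\text{for every closed nowhere dense $L\subseteq C$ there is $\tau\in\Gamma$ with $\tau L\cap L=\emptyset$.}
\end{equation}
Fix finite sets $\{1\}=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ with union $\Gamma$. Fix also a $\Gamma$-orbit $D\subseteq C$. It is countable.

A \emph{word} is a function from a finite interval of $\omega$ to $D$. The group $\Gamma$ acts coordinatewise on words and on infinite sequences: $(\sigma w)(k)=\sigma(w(k))$. For functions whose domains are adjacent intervals, $\cat$ denotes union.

\begin{dfn}
Let $a\in\omega$. Suppose we are given integers $a=b_0<b_1<\cdots$, words $w_n\in D^{[b_n,b_{n+1})}$, and nonempty finite sets $F_n\subseteq\Gamma$ such that
\begin{equation}\label{exhaust}
\text{every $\gamma\in\Gamma$ belongs to $F_n$ for all but finitely many $n$.}
\end{equation}
Then the set
\[
\prod_nF_nw_n=\{(\sigma_0w_0)\cat(\sigma_1w_1)\cat\cdots:\ \sigma_n\in F_n\text{ for all }n\}\subseteq D^{[a,\omega)}
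\]
is called an \emph{$a$-cube}, and the intervals $[b_n,b_{n+1})$ are its \emph{blocks}. The forcing $\Q$ is the set of all $0$-cubes, ordered by inclusion.
\end{dfn}

We give $D^{[a,\omega)}$ the product of the discrete topologies, so cubes are compact. Each cube is coded by a real. Inclusion between cubes is inclusion between their trees of initial segments, so it is absolute.

\begin{lem}\label{basic}
Let $K$ be an $a$-cube.
\begin{enumerate}
\item[(a)] If $\sigma\in\Gamma$, then $\sigma K$ is an $a$-cube. If $a'\le a$ and $t\in D^{[a',a)}$, then $t\cat K$ is an $a'$-cube.
\item[(b)] Every nonempty relatively open subset of $K$ contains an $a$-cube. If $K$ is covered by finitely many closed sets, then one of them contains an $a$-cube $K'\subseteq K$.
\item[(c)] Let $t\in D^{[0,a)}$ and $\sigma\in\Gamma$, and let $L\subseteq t\cat\sigma K$ be a $0$-cube. Then there is an $a$-cube $K'\subseteq K$ with $t\cat\sigma K'\subseteq L$.
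\item[(d)] For every finite $E\subseteq\Gamma$ there are $b>a$, a word $w\in D^{[a,b)}$ and a $b$-cube $K'$ such that $w\cat\rho K'\subseteq K$ for all $\rho\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $K=\prod_nF_nw_n$.

(a) The sets $\sigma F_n$ satisfy \eqref{exhaust}. A nonempty word $t$ can be added as a new first block, with the set $\{1\}$.

(b) For the first statement, replace finitely many $F_n$ by suitable singletons. For the second, note that one of the closed sets has nonempty interior relative to $K$.

(c) Fix values on enough initial blocks of $L$. This gives $b\ge a$, a word $u\in D^{[0,b)}$ and a $b$-cube $L'$ with $u\cat L'\subseteq L$. Necessarily $u=t\cat v$ for some word $v$. Put $K'=\sigma^{-1}(v\cat L')$.

(d) Let $F'_n=\{\gamma\in F_n:E\gamma\subseteq F_n\}$. These finite sets satisfy \eqref{exhaust}. Choose $n_0\ge1$ such that $F_n'\neq\emptyset$ for all $n\ge n_0$. Put $b=b_{n_0}$ and $K'=\prod_{n\ge n_0}F'_nw_n$, and take any $w\in\prod_{n<n_0}F_nw_n$.
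\end{proof}

By (b), a generic filter on $\Q$ determines a unique $x\in D^\omega\subseteq C^\omega$ that lies in all cubes of the filter. We call $x$ the \emph{generic sequence}.

A \emph{chain} is an increasing sequence $\bar N=(N_j)_{j<\omega}$ of closed nowhere dense subsets of $C$. For $x\in C^\omega$ and $\A\subseteq\mathcal P(\omega)$, we say that $\bar N$ \emph{covers} $(x,\A)$ if for every $A\in\A$ there is $j$ with $x[A]\subseteq N_j$.

The next lemma plays the role of the lemma on Mathias forcing in \cite{Sh723}.

\begin{lem}[Separation]\label{sep}
For every $K\in\Q$ and every chain $\bar N$ there are $K^0,K^1\le K$ such that the following holds in every generic extension. If $x\in K^0$, $y\in K^1$, and $\bar N$ covers both $(x,\A)$ and $(y,\A')$, then $A\cap B$ is finite for all $A\in\A$ and $B\in\A'$.
\end{lem}

\begin{proof}
Write $K=\prod_nF_nw_n$. For each $m$ the set
\[
L_m=\bigcup_{\sigma\in\Gamma_m}\sigma^{-1}N_m
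\]
is closed nowhere dense. By \eqref{move}, choose $\tau_m\in\Gamma$ with $\tau_mL_m\cap L_m=\emptyset$.

By \eqref{exhaust} there is $n_0$ such that for every $n\ge n_0$ some $m\le n$ satisfies $\Gamma_m\cup\Gamma_m\tau_m\subseteq F_n$. Let $m(n)$ be the largest such $m$. Again by \eqref{exhaust}, $m(n)\to\infty$.

Define $K^0$ and $K^1$ by keeping the factors $F_nw_n$ for $n<n_0$, and replacing the $n$-th factor, for $n\ge n_0$, by
\[
\Gamma_{m(n)}w_n\quad\text{in }K^0,\qquad\qquad \Gamma_{m(n)}(\tau_{m(n)}w_n)\quad\text{in }K^1.
\]
Both are cubes because $m(n)\to\infty$, and both are contained in $K$.

Now let $x\in K^0$ and $y\in K^1$, in any generic extension, and fix $j$. Let $k$ lie in the $n$-th block, where $n\ge n_0$ and $m:=m(n)\ge j$. There are $\sigma,\sigma'\in\Gamma_m$ with
\[
x(k)=\sigma w_n(k),\qquad y(k)=\sigma'\tau_mw_n(k).
\]
If both of these points were in $N_j\subseteq N_m$, then both $w_n(k)$ and $\tau_mw_n(k)$ would be in $L_m$. This contradicts the choice of $\tau_m$. Hence, for every $j$, only finitely many $k$ satisfy both $x(k)\in N_j$ and $y(k)\in N_j$. Since the chain is increasing, the lemma follows.
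\end{proof}

\section{Properness and the Sacks property}

For a nonempty set $I$, let $\Q^I$ be the countable support product. Its conditions are the countable partial functions from $I$ to $\Q$. We have $q\le p$ if $\dom q\supseteq\dom p$ and $q(\alpha)\subseteq p(\alpha)$ for all $\alpha\in\dom p$. Put
\[
h(n)=\bigl(|\Gamma_0|\cdot|\Gamma_1|\cdots|\Gamma_n|\bigr)^{n+1}.
\]

\begin{lem}[Fusion]\label{fusion}
Let $\theta$ be a sufficiently large regular cardinal. Let $M\prec H(\theta)$ be countable and contain $I$, $D$, $(\Gamma_m)_{m<\omega}$ and a condition $p\in\Q^I$. For each $n$ let $E_n\in M$ be a dense open subset of $\Q^I$. Then there are $q\le p$ and sets $A_n\subseteq E_n\cap M$ such that $|A_n|\le h(n)$ and $A_n$ is predense below $q$, for all $n$.
\end{lem}

\begin{proof}
Enumerate $I\cap M$ without repetitions as $\{\alpha_i:i<\nu\}$, where $1\le\nu\le\omega$. The construction has $\omega$ stages. Each stage involves finitely many choices, all made in $M$. The index $i$ and the coordinate $\alpha_i$ are \emph{active} at stage $n$ if $i\le n$.

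During stage $n$ we maintain the following data.
\begin{itemize}
\item A condition $r$ whose domain contains no active coordinate.
\item For each active $i$, writing $m=n-i$: words $w^i_0,\dots,w^i_{m-1}$, whose domains are consecutive nonempty intervals with union some $[0,a)$, and an $a$-cube $K^i$.
\end{itemize}
Let $T^i=\prod_{l<m}\Gamma_lw^i_l$. This is a finite subset of $D^{[0,a)}$. When $m=0$ we have $a=0$ and $T^i=\{\emptyset\}$.

A \emph{selection} is a choice of a pair $(t_i,\sigma_i)\in T^i\times\Gamma_{n-i}$ for each active $i$. There are at most $h(n)$ selections. The \emph{condition of} a selection is
\[
r\cup\{(\alpha_i,\ t_i\cat\sigma_iK^i): i\text{ active}\}.
\]
Before stage $0$, let $r=p$. Stage $n$ consists of three steps.

\smallskip
\emph{Step 1: activate a coordinate.} If $n<\nu$, put $K^n=r(\alpha_n)$ and remove $\alpha_n$ from the domain of $r$. If $\alpha_n$ was not in that domain, let $K^n$ be any $0$-cube in $M$.

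\smallskip
\emph{Step 2: meet $E_n$.} Treat the selections one at a time. Given a selection, extend its current condition to some $e\in E_n\cap M$. Replace $r$ by the restriction of $e$ to the coordinates that are not active. By Lemma~\ref{basic}(c), shrink each active $K^i$ so that $t_i\cat\sigma_iK^i\subseteq e(\alpha_i)$.

The condition of this selection is now below $e$, and the conditions of the other selections have only become stronger. As $E_n$ is open, at the end of this step the conditions of all selections lie in $E_n\cap M$. Let $A_n$ be the set of these conditions. Record the current values
\[
r_n=r,\qquad \mathcal B^i_n=\{t\cat\sigma K^i:t\in T^i,\ \sigma\in\Gamma_{n-i}\},\qquad X^i_n=\bigcup\mathcal B^i_n.
\]

\smallskip
\emph{Step 3: add a block.} For each active $i$, with $m=n-i$, apply Lemma~\ref{basic}(d) to $K^i$ and the finite set $\Gamma_m^{-1}\Gamma_{m+1}$. This gives a word $w$ and a cube $K'$. For $t\in T^i$, $\sigma\in\Gamma_m$ and $\sigma'\in\Gamma_{m+1}$ we have
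\begin{equation}\label{nest}
t\cat(\sigma w)\cat\sigma'K'=t\cat\sigma\bigl(w\cat\sigma^{-1}\sigma'K'\bigr)\subseteq t\cat\sigma K^i.
\end{equation}
Put $w^i_m=w$, replace $K^i$ by $K'$, and pass to stage $n+1$.

\smallskip
This completes the construction. Define $q\in\Q^I$, with domain $I\cap M$, by
\[
q(\alpha_i)=\prod_{m<\omega}\Gamma_mw^i_m.
\]
By \eqref{nest}, the compact sets $X^i_n$ decrease with $n\ge i$. A member of $q(\alpha_i)$ agrees on its first $n-i$ blocks with a member of $X^i_n$, for every $n\geq i$. Since these sets are closed and decreasing, it follows that
\begin{equation}\label{inside}
q(\alpha_i)\subseteq X^i_n\qquad\text{for all }n\ge i.
\end{equation}
The domain of $r_n$ is countable and belongs to $M$, so it is contained in $I\cap M$. If $\alpha_i\in\dom r_n$, then $i>n$ and $q(\alpha_i)\subseteq X^i_i\subseteq r_n(\alpha_i)$. Thus $q\le r_n$ for every $n$. In the same way, $q\le p$.

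Finally, fix $n$ and $q'\le q$. For each $i$ active at stage $n$, use \eqref{inside} and Lemma~\ref{basic}(b) to shrink $q'(\alpha_i)$ to a cube contained in a single member of $\mathcal B^i_n$. The resulting condition is below $q'$ and below a member of $A_n$. Hence $A_n$ is predense below $q$.
\end{proof}

\begin{cor}\label{sacks}
Every product $\Q^I$, and in particular $\Q$ itself, is proper and has the Sacks property.
\end{cor}

\begin{proof}
If the $E_n$ enumerate the dense open sets in $M$, then the condition $q$ of Lemma~\ref{fusion} is $M$-generic. This proves properness.

Let $\dot f\in M$ name a member of $\omega^\omega$, and let $E_n$ be the set of conditions deciding $\dot f\on h(n+1)$. Below $q$ there are at most $h(n)$ possible values for this restriction. The function $h$ is nondecreasing and unbounded, and $h(0)=1$. So for each $k$ there is $n$ with $h(n)\le k+1<h(n+1)$. Hence there are at most $k+1$ possible values for $\dot f(k)$ below $q$.
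\end{proof}

We need the following well-known consequence of the Sacks property, and include a proof.

\begin{lem}\label{cover}
Suppose that $V\subseteq W$ has the Sacks property. In $W$, let $x\in C^\omega$ and let $\A\subseteq\I_x$ be countable. Then some chain coded in $V$ covers $(x,\A)$.
\end{lem}

\begin{proof}
We may assume $\A\neq\emptyset$. In $W$, list the closures of the sets $x[A]$, for $A\in\A$, as $(Z_j)_{j<\omega}$. In $V$, enumerate $\omega\times2^{<\omega}$ as $(j_n,s_n)_{n<\omega}$.

An \emph{$n$-pattern} consists of integers $|s_n|=l_0<l_1<\dots<l_{n+1}$ and functions $v_i\in2^{[l_i,l_{i+1})}$ for $i\le n$. If $Z$ is nowhere dense and $l\in\omega$, then there are $l'>l$ and $v\in2^{[l,l')}$ such that no member of $Z$ extends $v$. (Treat the finitely many members of $2^l$ in turn.) So in $W$ we can choose, for each $n$, an $n$-pattern $\pi_n$ none of whose $v_i$ is extended by a member of $Z_{j_n}$. By the Sacks property there is $S\in V$ such that each $S(n)$ is a set of at most $n+1$ many $n$-patterns and $\pi_n\in S(n)$.

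Work in $V$ and fix $n$. For $i=0,\dots,|S(n)|-1$ in turn, choose among the unused patterns in $S(n)$ one whose $l_{i+1}$ is least, and take its function $v_i$. The domain of each chosen function starts no earlier than the previous one ends. So some $u_n\in2^{<\omega}$ extends $s_n$ and all the chosen functions. One of those functions comes from $\pi_n$, so $[u_n]\cap Z_{j_n}=\emptyset$.

The set $N'_j=C\setminus\bigcup\{[u_n]:j_n=j\}$ is therefore closed nowhere dense and contains $Z_j$. The sets $N_j=\bigcup_{i\le j}N'_i$ form the required chain.
\end{proof}

\section{Proof of Theorem \ref{A}}

Assume CH, and let $\P=\Q^\kappa$. Let $\dot x_\alpha$ name the generic sequence at coordinate $\alpha$.

By Corollary~\ref{sacks}, $\P$ is proper and has the Sacks property. Since $|\Q|=\aleph_1$, the $\Delta$-system lemma shows that $\P$ is $\aleph_2$-cc. So $\P$ preserves cardinals.

By \eqref{move}, no point of $D$ is fixed by all of $\Gamma$, so every cube has more than one element. By Lemma~\ref{basic}(b) and density, the $\dot x_\alpha$ are forced to be distinct. By Lemma~\ref{fusion}, every real of the extension has a name built from countably many conditions, and there are $\kappa^{\aleph_0}=\kappa$ such names. Hence $\P$ forces $\mathfrak c=\kappa$.

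By Theorem~\ref{cohen}, it remains to show that $\P$ forces $(\dagger)$. Suppose that $p$ forces that $x\mapsto\dot\A_x$ is an assignment as in $(\dagger)$. For each $\alpha<\omega_2$, Lemma~\ref{cover} gives a condition $p_\alpha\le p$ and a chain $\bar N^\alpha$ in $V$ such that
\[
p_\alpha\Vdash\bar N^\alpha\text{ covers }(\dot x_\alpha,\dot\A_{\dot x_\alpha}).
\]
We may assume that $\alpha\in\dom p_\alpha$.

There are only $\aleph_1$ cubes and $\aleph_1$ chains. By CH and the $\Delta$-system lemma, there is $X\subseteq\omega_2$ of size $\aleph_2$ such that:
\begin{itemize}
\item the sets $\dom p_\alpha$, for $\alpha\in X$, form a $\Delta$-system whose root is disjoint from $X$;
\item the conditions $p_\alpha$, for $\alpha\in X$, agree on the root;
\item there are $K$ and $\bar N$ with $p_\alpha(\alpha)=K$ and $\bar N^\alpha=\bar N$ for all $\alpha\in X$.
\end{itemize}
Take distinct $\alpha,\beta\in X$, and let $K^0,K^1\le K$ be given by Lemma~\ref{sep} for $K$ and $\bar N$. Let $q$ be obtained from $p_\alpha\cup p_\beta$ by replacing the value at $\alpha$ with $K^0$ and the value at $\beta$ with $K^1$.

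Then $q\le p_\alpha,p_\beta$, and $q$ forces $\dot x_\alpha\in K^0$ and $\dot x_\beta\in K^1$. By Lemma~\ref{sep}, $q$ forces that $\dot x_\alpha$ and $\dot x_\beta$ satisfy the conclusion of $(\dagger)$. \qed

\section{Proof of Theorem \ref{B}}

An ideal $\mathcal J$ of countable subsets of a set $X$, containing the finite sets, is a \emph{P-ideal} if for any $J_0,J_1,\ldots\in\mathcal J$ there is $J\in\mathcal J$ with every $J_n\setminus J$ finite. PID says that every P-ideal satisfies one of the following:
\begin{enumerate}
\item[(i)] there is an uncountable $Y\subseteq X$ all of whose countable subsets are in $\mathcal J$;
\item[(ii)] $X$ is a countable union of sets, each having finite intersection with every member of $\mathcal J$.
\end{enumerate}

We use the following published results.
\begin{enumerate}
\item[(F1)] A countable support iteration of proper forcings with the Sacks property is proper and has the Sacks property. At a stage of cofinality $\omega_1$, every real has already appeared at an earlier stage. See \cite[Chapters III and VI]{PIF} or \cite[Chapter 6]{BJ}.
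\item[(F2)] If a P-ideal fails (ii), then some proper forcing that adds no reals forces (i) for it. This is the single step of the consistency proof for PID in Todor\v cevi\'c \cite{To}, which extends Abraham and Todor\v cevi\'c \cite{AT}.
\item[(F3)] Under PID, every ccc complete Boolean algebra that adds no unbounded real is a Maharam algebra \cite{BJP,Ve}.
\item[(F4)] Every atomless Maharam algebra adds a splitting real \cite{BJP,Ve}. The product of two atomless Maharam algebras adds a Cohen real \cite{FV2}.
\end{enumerate}

\begin{thm}\label{pid}
If there is a supercompact cardinal, then $(\dagger)$ and PID hold together in a forcing extension.
\end{thm}

\begin{proof}
Let $\kappa$ be supercompact, and let $\ell:\kappa\to V_\kappa$ be a Laver function \cite{La}. Let $S=\{\delta<\kappa:\operatorname{cf}\delta=\omega_1\}$, computed in $V$. Define a countable support iteration $(\P_\delta,\dot\Q_\delta:\delta<\kappa)$, with limit $\P_\kappa$, as follows.
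\begin{itemize}
\item If $\delta\in S$, then $\dot\Q_\delta$ names the forcing $\Q$ of $V^{\P_\delta}$, with a largest element adjoined. Let $\dot x_\delta$ name its generic sequence.
\item If $\delta$ is inaccessible and $\ell(\delta)$ is a $\P_\delta$-name for a proper forcing that adds no reals, then $\dot\Q_\delta=\ell(\delta)$.
\item Otherwise $\dot\Q_\delta$ is trivial.
\end{itemize}
By Corollary~\ref{sacks} and (F1), $\P_\kappa$ is proper and has the Sacks property. As usual, $|\P_\delta|<\kappa$ for $\delta<\kappa$, and $\P_\kappa$ is $\kappa$-cc. Let $G$ be $\P_\kappa$-generic, and write $G_\delta$ for its restriction to $\P_\delta$. In $V[G]$, the cardinal $\kappa$ is regular and $S$ is stationary.

\medskip
\emph{PID holds in $V[G]$.} We use Baumgartner's argument for the consistency of PFA. In $V[G]$, let $\R$ be a proper forcing that adds no reals, and let $\mathcal D$ be a family of $\aleph_1$ dense subsets of $\R$. Choose a name $\dot\R$ that is forced to be proper and to add no reals. For a sufficiently large $\lambda$, choose a $\lambda$-supercompactness embedding $j:V\to M$ with $j(\ell)(\kappa)=\dot\R$. Then $j(\P_\kappa)$ begins with $\P_\kappa*\dot\R$.

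Take a generic $G*g*H$ for $j(\P_\kappa)$, and lift $j$ to $j:V[G]\to M[G*g*H]$. The set $j[g]$ belongs to the target model, and it generates a filter on $j(\R)$ meeting every member of $j(\mathcal D)=j[\mathcal D]$. By elementarity, $V[G]$ contains a filter on $\R$ meeting every member of $\mathcal D$.

Now let $\mathcal J$ be a P-ideal on $X$ that fails (ii), and let $\R$ be given by (F2). Let $\dot e$ name an injection of $\omega_1$ into a witness for (i). For $\xi<\omega_1$, consider the dense set of conditions that decide $\dot e(\xi)$ and force $\dot e[\xi]\subseteq J$ for some particular $J\in\mathcal J$. A filter meeting all these sets yields a witness for (i) in $V[G]$.

\medskip
\emph{$(\dagger)$ holds in $V[G]$.} This is the pressing down and density argument of \cite{Sh723}. Fix a name that is forced to be an assignment $x\mapsto\dot\A_x$ as in $(\dagger)$.

Let $\delta\in S$, let $K$ be a $0$-cube coded in $V[G_\delta]$, and let $\bar N$ be a chain coded in $V$. Say that $(K,\bar N)$ is \emph{available at $\delta$} if there is $s\in\P_\kappa$ such that
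\[
s\on\delta\in G_\delta,\qquad s(\delta)^{G_\delta}=K,\qquad s\Vdash\bar N\text{ covers }(\dot x_\delta,\dot\A_{\dot x_\delta}).
\]
By Lemma~\ref{cover} and genericity, at every $\delta\in S$ some pair $(K_\delta,\bar N^\delta)$ is available, with a witness $s\in G$. By (F1), a code for $K_\delta$ lies in $V[G_\alpha]$ for some $\alpha<\delta$. By Fodor's lemma in $V[G]$, a single $\alpha$ works for stationarily many $\delta$. The model $V[G_\alpha]$ has fewer than $\kappa$ reals. Hence a single pair $(K,\bar N)$, coded in $V[G_\alpha]$, is available at unboundedly many $\delta\in S$.

In $V[G_\alpha]$, let $K^0,K^1\le K$ be given by Lemma~\ref{sep} for $K$ and $\bar N$. Choose $\P_\alpha$-names $\dot K,\dot K^0,\dot K^1$ for these cubes, such that it is forced that they are cubes and that $\dot K^0,\dot K^1\subseteq\dot K$. Choose $p\in G$ forcing that $(\dot K,\bar N)$ is available at unboundedly many $\delta\in S$. We claim that, for each $i<2$,
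\begin{equation}\label{realize}
p\Vdash\text{there is $\delta\in S$ such that $\dot x_\delta\in\dot K^i$ and $\bar N$ covers $(\dot x_\delta,\dot\A_{\dot x_\delta})$.}
\end{equation}

Let $r\le p$, and take a generic filter $G'$ containing $r$. In $V[G']$ the pair $(\dot K^{G'},\bar N)$ is available at some $\delta\in S$ that lies above $\alpha$ and above the support of $r$. Let $s$ witness this. Choose $u\in G'_\delta$ that is below both $r\on\delta$ and $s\on\delta$ and that forces $s(\delta)=\dot K$. In $V$, define $q\in\P_\kappa$ by
\[
q\on\delta=u,\qquad q(\delta)=\dot K^i,\qquad q(\xi)=s(\xi)\quad\text{for }\xi>\delta.
\]
Then $q\le r$ and $q\le s$, and $q$ forces $\dot x_\delta\in\dot K^i$. This proves \eqref{realize}.

So in $V[G]$ there are $x\in K^0$ and $y\in K^1$ such that $\bar N$ covers both $(x,\A_x)$ and $(y,\A_y)$. By Lemma~\ref{sep}, they satisfy the conclusion of $(\dagger)$.
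\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Work in the model of Theorem~\ref{pid}.

(1) Let $b$ be the Boolean value of ``there is no unbounded real''. If $b\ne0$, then $B\on b$ is a Maharam algebra by (F3). By Theorem~\ref{cohen}, $-b$ forces that there is a Cohen real.

(2) Pass to the Boolean completion. By (1), densely many conditions either force that there is a Cohen real or have an atomless Maharam algebra below them. Cohen reals are splitting, and the other case is covered by (F4).

(3) Pass to the completions of the two factors. Any condition of the product can be strengthened so that each of its two coordinates is of one of the two kinds in (2). If either coordinate forces that there is a Cohen real, we are done. Otherwise apply (F4).
\end{proof}

\section{Further consequences of $(\dagger)$}

A nonprincipal ultrafilter on $\omega$ is \emph{nowhere dense} if it meets $\I_x$ for every $x\in C^\omega$. So $(\dagger)$ immediately implies that there are no nowhere dense ultrafilters. We record two more consequences. Both hold in the model of Theorem~\ref{A}, and hence with arbitrarily large continuum.

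A \emph{P-measure} is a finitely additive probability measure $\mu$ on $\mathcal P(\omega)$, vanishing on points, such that every decreasing sequence $(A_n)$ has a pseudointersection of measure $\inf_n\mu(A_n)$. Mekler showed that there are none in Shelah's model without P-points. See \cite{BCM} for this, and for partial results about Silver extensions.

\begin{prop}
Assume $(\dagger)$. Then there are no P-measures. Moreover, a ccc generic extension without Cohen reals contains no P-points. In particular, no random extension contains a P-point.
\end{prop}

\begin{proof}
Suppose that $\mu$ is a P-measure, and let $x\in C^\omega$. The function $U\mapsto\mu(x^{-1}[U])$ on clopen sets extends to a Borel probability measure $\nu$ on $C$. Take a countable dense set containing no atom of $\nu$, and cover it by an open set of measure less than $1/2$. The complement $N$ of this open set is closed nowhere dense, and $\nu(N)>1/2$.

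The decreasing sets $\{k:[x(k)\on n]\cap N\ne\emptyset\}$ have a pseudointersection $A_x$ with $\mu(A_x)=\nu(N)>1/2$. By Lemma~\ref{approach}, $A_x\in\I_x$. Any two of the sets $A_x$ have infinite intersection, contrary to $(\dagger)$.

Next, suppose that a condition $p_0$ of a ccc forcing forces that $\dot{\mathcal U}$ is a P-point and that there is no Cohen real. By Theorem~\ref{cohen}, it also forces that there is no unbounded real. Fix $x\in C^\omega\cap V$, and work in an extension by a generic filter containing $p_0$.

Since $\mathcal U$ is a P-point, $x$ converges along some $B\in\mathcal U$. The limit lies in a closed nowhere dense set $N$ coded in $V$. For each $n$, only finitely many $k\in B$ satisfy $[x(k)\on n]\cap N=\emptyset$. So there is $g\in\omega^\omega\cap V$ such that $B$ is contained in
\[
A=\{k:\text{for all $n$, if $k\ge g(n)$ then }[x(k)\on n]\cap N\ne\emptyset\}.
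\]
Thus $A\in\mathcal U$. Also $A\in V$, and $A\in\I_x$ by Lemma~\ref{approach}.

Back in $V$, for each $x$ choose a maximal antichain below $p_0$, each member of which forces a particular set from $\I_x$ into $\dot{\mathcal U}$. Let $\A_x$ be the countable family of these sets. For any $x$ and $y$, some condition forces a member of $\A_x$ and a member of $\A_y$ into $\dot{\mathcal U}$. These two sets have infinite intersection, contrary to $(\dagger)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} U. Abraham and S. Todor\v cevi\'c, \emph{Partition properties of $\omega_1$ compatible with CH}, Fund. Math. 152 (1997).

\bibitem{BJP} B. Balcar, T. Jech and T. Paz\'ak, \emph{Complete ccc Boolean algebras, the order sequential topology, and a problem of von Neumann}, Bull. London Math. Soc. 37 (2005); arXiv:math/0312473.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

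\bibitem{BlSh} A. B{\l}aszczyk and S. Shelah, \emph{Regular subalgebras of complete Boolean algebras}, J. Symbolic Logic 66 (2001); arXiv:math/9712285.

\bibitem{BCM} P. Borodulin-Nadzieja, J. Cancino-Manr\'iquez and A. Morawski, \emph{P-measures in models without P-points}, arXiv:2401.14042.

\bibitem{CaZa} J. Cancino-Manr\'iquez and J. Zapletal, \emph{On the Isbell problem}, arXiv:2410.08699.

\bibitem{ChGu} D. Chodounsk\'y and O. Guzm\'an, \emph{There are no P-points in Silver extensions}, Israel J. Math. 232 (2019); arXiv:1703.02082.

\bibitem{FV1} I. Farah and B. Veli\v ckovi\'c, \emph{Von Neumann's problem and large cardinals}, Bull. London Math. Soc. 38 (2006).

\bibitem{FV2} I. Farah and B. Veli\v ckovi\'c, \emph{Maharam algebras and Cohen reals}, Proc. Amer. Math. Soc. 135 (2007), 2283--2290.

\bibitem{La} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978).

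\bibitem{RaSt} D. Raghavan and J. Stepr\=ans, \emph{Adding ultrafilters to Shelah's model for no nowhere dense ultrafilters}, arXiv:2408.04446.

\bibitem{RoSh} A. Ros{\l}anowski and S. Shelah, \emph{Simple forcing notions and forcing axioms}, J. Symbolic Logic 62 (1997); arXiv:math/9606228.

\bibitem{Sh480} S. Shelah, \emph{How special are Cohen and random forcings, i.e.\ Boolean algebras of the family of subsets of reals modulo meagre or null}, Israel J. Math. 88 (1994), 159--174.

\bibitem{Sh594} S. Shelah, \emph{There may be no nowhere dense ultrafilter}, arXiv:math/9611221.

\bibitem{Sh630} S. Shelah, \emph{Non-elementary proper forcing notions}, arXiv:math/9712283.

\bibitem{PIF} S. Shelah, \emph{Proper and Improper Forcing}, 2nd ed., Springer, 1998.

\bibitem{Sh723} S. Shelah, \emph{Consistently there is no non trivial ccc forcing notion with the Sacks or Laver property}, Combinatorica 21 (2001).

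\bibitem{Ta} M. Talagrand, \emph{Maharam's problem}, Ann. of Math. 168 (2008).

\bibitem{To} S. Todor\v cevi\'c, \emph{A dichotomy for P-ideals of countable sets}, Fund. Math. 166 (2000), 251--267.

\bibitem{Ve} B. Veli\v ckovi\'c, \emph{CCC forcing and splitting reals}, Israel J. Math. 147 (2005).

\end{thebibliography}

\end{document}
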